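\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Oh{\mathcal{O}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Mat{\mathrm{Mat}}
\def\mult{\mathrm{mult}}
\def\ot{\otimes}
\def\a{\alpha}
\def\ula{{\underline{\lambda}}}
\def\br{{\underline{R}}}
\def\lan{\langle}
\def\ran{\rangle}
\newcommand{\ol}[1]{\overline{#1}}

\title[Multiplicity Obstructions and Tensor Rank]
{No Multiplicity Obstructions for Border Rank Beyond $m^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{geometric complexity theory, border rank, multiplicity obstructions,
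secant varieties, Kronecker coefficients, partial derivatives}
\subjclass[2020]{68Q17, 14N07, 20G05}

\begin{document}

\begin{abstract}
B\"urgisser and Ikenmeyer carried geometric complexity theory over to the border rank
of tensors $w\in\C^m\ot\C^m\ot\C^m$. They showed that representations of $\SL_m^3$
yield only trivial bounds, and that representations of $G=\GL_m^3$ escape this barrier.
How far $G$-representations can go was left open.

We prove a barrier for the method in its strongest form, in which full multiplicities are compared.
For every $w$ and every $r\ge 25\,m^{3/2}$, the coordinate ring of the orbit closure of $w$
embeds as a $G$-module into the coordinate ring of the variety of tensors of border rank at most~$r$.
Hence no multiplicity obstruction, of any degree, certifies border rank above $25\,m^{3/2}$,
although almost all tensors have border rank above $m^2/3$.
In particular, every triple of partitions with at most $m$ parts and positive Kronecker coefficient
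occurs for the unit tensor of size~$r$.
The main step is to show that every equation for border rank $r\ge 5m$ has
$2^{\Omega(r^2/m)}$ linearly independent partial derivatives.
The bound is not strong enough to settle the case of matrix multiplication.
\end{abstract}

\maketitle

\section{Introduction}

The geometric complexity theory (GCT) of Mulmuley and Sohoni~\cite{gct1,gct2}
seeks lower bounds by comparing the representations in the coordinate rings of two orbit closures.
B\"urgisser and Ikenmeyer~\cite{BI11} worked out this program for border rank.
If a tensor $w$ has border rank at most~$r$, then each irreducible representation
occurs for the unit tensor $\lan r\ran$ at least as often as it does for~$w$.
A representation violating this inequality is a \emph{multiplicity obstruction}.
It is an \emph{occurrence obstruction} if it does not occur for $\lan r\ran$ at all.

For a product of special linear groups, occurrence obstructions prove nothing
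nontrivial~\cite[Thm.~4.6]{BI11}. For a product of general linear groups the situation is better:
the same authors found obstructions for $n\times n$ matrix multiplication, and later reached
the bound $\frac32n^2-2$ in this way~\cite{BI13}.
This left the basic question whether multiplicities can, at least in principle,
detect the border rank of a hard tensor.

For permanent versus determinant, B\"urgisser, Ikenmeyer, and Panova~\cite{BIP19}
ruled out occurrence obstructions. Attention then moved to multiplicity obstructions,
which are provably stronger in some settings~\cite{DIP19,IK20}.
For tensors, moment polytopes have been separated in~\cite{BCL25}.
There are also barriers for linear flattenings~\cite{EGOW18,GMOW19,Lov26},
but they do not apply to GCT, since highest weight vectors need not be minors of a flattening.
We know of no published bound on the power of multiplicity obstructions,
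or even of occurrence obstructions for general linear groups, for tensors of order three.

We answer the question in the negative.
For tensors of format $(m,m,m)$, multiplicities cannot prove a lower bound exceeding $25\,m^{3/2}$
(Theorem~\ref{th:main} and Corollary~\ref{cor:main}).
There is no hypothesis on the tensor, on the degree, or on the shape of the partitions.
Since the generic border rank is about $m^2/3$, the method misses the truth
by a factor of order $\sqrt m$ for almost every tensor.

The proof computes no multiplicities, and it avoids the extension problem of~\cite[\S7]{BI11}.
An orbit closure has a small Hilbert function, so its coordinate ring can be represented
by polynomials with few partial derivatives (Lemma~\ref{le:orbit}).
We show that an equation for border rank~$r$ must have many (Theorem~\ref{th:partials}).
Restricting the representatives to the tensors of border rank at most $r$ is therefore injective.
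The lower bound on derivatives rests on a degree bound (Theorem~\ref{th:degree}),
which we derive from the spectrum of Jucys--Murphy elements.
For $r>12m$ it is stronger than the classical bound $r+1$ from~\cite{LM04}.

Two ideas are borrowed. Counting derivatives through a leading monomial is a standard device,
cf.~\cite{FSTW16}. For order three it is too weak here, but it suffices
for higher order (\S\ref{se:higher}).
Degenerating a polynomial to a product of principal minors in order to count its derivatives
is due to Andrews and Forbes~\cite{AF22}, who treated determinantal ideals.
We apply this to all slices of a tensor at once.

Our result has a clear limitation. For $n\times n$ matrix multiplication we have $m^{3/2}=n^3$,
so it does not exclude obstructions for that tensor, nor superlinear bounds in general.
We discuss this in \S\ref{se:mamu}. The two longer proofs are collected in \S\ref{se:proofs}.

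\section{Preliminaries}

\subsection{Border rank}

Let $W:=W_1\ot W_2\ot W_3$ with $W_i=\C^m$, and let $G:=\GL_m\times\GL_m\times\GL_m$.
We write $\sigma_r\subseteq W$ for the closure of the set of sums of $r$ indecomposable tensors
$v_1\ot v_2\ot v_3$. The \emph{border rank} $\br(w)$ is the least $r$ with $w\in\sigma_r$.
The $\sigma_r$ are $G$-stable cones, $\sigma_r+\sigma_{r'}\subseteq\sigma_{r+r'}$,
and $\sigma_{m^2}=W$. Counting dimensions gives $\br(w)>m^2/3$ for almost all~$w$.

\subsection{Multiplicities}

For a closed $G$-stable cone $Z\subseteq W$, let $I(Z)$ be its vanishing ideal
and $\Oh(Z)=\Oh(W)/I(Z)$ its graded coordinate ring.
For a triple $\ula$ of partitions, $\mult_\ula(Z)$ denotes
the multiplicity of the irreducible module $V_\ula(G)^*$ in $\Oh(Z)$.
As in~\cite{BI11} we put
$$
 S(w):=\{\ula\mid \mult_\ula(\ol{Gw})>0\}.
$$
The \emph{Kronecker semigroup} $K(m,m,m)$ consists of the triples of partitions
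with at most $m$ parts whose Kronecker coefficient is positive.
It equals $S(w)$ for almost all $w\in W$~\cite[Lemma~3.2]{BI11}.

For $r\ge m$ we regard $W$ as a subspace of $W':=\C^r\ot\C^r\ot\C^r$, on which $G':=\GL_r^3$ acts.
The orbit closure of the unit tensor $\lan r\ran:=\sum_{i=1}^r e_i\ot e_i\ot e_i$
consists of all tensors in $W'$ of border rank at most~$r$.
A \emph{multiplicity obstruction} to $\br(w)\le r$ is a triple $\ula$ with
$\mult_\ula(\ol{G'w})>\mult_\ula(\ol{G'\lan r\ran})$.
The following inheritance property lets us stay inside~$W$.

\begin{lemma}\label{le:inherit}
Let $w\in W$. If the partitions in $\ula$ have at most $m$ parts, then
$$
 \mult_\ula(\ol{G'w})=\mult_\ula(\ol{Gw}),\qquad
 \mult_\ula(\ol{G'\lan r\ran})=\mult_\ula(\sigma_r).
$$
Otherwise $\mult_\ula(\ol{G'w})=0$.
\end{lemma}

\begin{proof}
The assertions on $w$ are shown in the proof of~\cite[Prop.~3.3]{BI11}.
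For the unit tensor, let $p\colon W'\to W$ be the coordinate projection.
Choose the Borel subgroups so that the variable $x_{111}$ is a highest weight vector.
By its weight, a highest weight vector of type $\ula$ in $\Oh(W')$
involves only the $x_{ijk}$ with $i,j,k\le m$.
So these vectors are exactly the $f\circ p$, where $f\in\Oh(W)$ is a highest weight vector of type~$\ula$.
The multiplicity for a variety is the dimension of the space of their restrictions to it.
Now use $p(\ol{G'\lan r\ran})=\sigma_r$.
\end{proof}

\subsection{Partial derivatives}

For a form $f$, let $h_f(j)$ be the dimension of the span of its partial derivatives of order~$j$,
and put $H_f(z):=\sum_j h_f(j)z^j$.
We shall use three elementary facts.
\begin{itemize}
\item[(D1)] $h_f(j)$ is invariant under invertible linear substitutions.
Being a matrix rank, it is lower semicontinuous on forms of a given degree.
\item[(D2)] $h_f(j)$ does not increase when $f$ is restricted to a linear subspace.
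\item[(D3)] $H_{fg}=H_fH_g$ if $f$ and $g$ involve disjoint sets of variables.
\end{itemize}

We equip polynomial rings with the Hermitian inner product $\lan f,g\ran:=(\bar g(\partial)f)(0)$,
where $\bar g$ has the conjugate coefficients.
It is invariant under unitary substitutions and satisfies
\begin{equation}\label{eq:adjoint}
 \lan \bar g(\partial)f,\,q\ran=\lan f,\,gq\ran .
\end{equation}

\section{Equations for border rank}

\subsection{Degree}

Let $\partial_t$ denote the derivative in the direction $t\in W$.
For a nonconstant form $f\in\Oh(W)$, let $\a(f)$ be the largest $\a$ such that
$\partial_t^\a f\ne0$ for some indecomposable~$t$.
We have $\a(f)\ge1$, since the indecomposable tensors span~$W$.

\begin{proposition}\label{pro:line}
Every nonconstant form $f\in\Oh(W)$ satisfies $\deg f\le 3m\,\a(f)^2$.
\end{proposition}

The proof is given in \S\ref{se:proof-line}.

\begin{theorem}\label{th:degree}
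A nonzero form vanishing on $\sigma_r$ has degree at least $r^2/(12m)$.
\end{theorem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial.
Let $r\ge 1$, let $f$ have degree $d$ and vanish on $\sigma_r$, and put $\a:=\a(f)$.
Choose an indecomposable $t$ with $\partial_t^\a f\ne0$.
Since $f(x+\varepsilon t)=0$ for all $x\in\sigma_{r-1}$ and all $\varepsilon$,
the form $\partial_t^\a f$ vanishes on $\sigma_{r-1}$.
Hence $\sqrt{12m(d-\a)}\ge r-1$. By Proposition~\ref{pro:line},
$$
 \sqrt d-\sqrt{d-\a}\ \ge\ \frac{\a}{2\sqrt d}\ \ge\ \frac1{\sqrt{12m}} .
$$
Therefore $\sqrt{12md}\ge r$.
\end{proof}

\begin{corollary}\label{cor:order}
Let $f$ vanish on $\sigma_r$ and let $r'\le r$.
Then $f$ vanishes to order at least $(r-r')^2/(12m)$ at every point of $\sigma_{r'}$.
\end{corollary}

\begin{proof}
For $x\in\sigma_{r'}$ and $y\in\sigma_{r-r'}$ we have $f(x+\varepsilon y)=0$ for all~$\varepsilon$.
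So each homogeneous term in the Taylor expansion of $f$ at $x$ vanishes on $\sigma_{r-r'}$.
Apply Theorem~\ref{th:degree} to the lowest nonzero term.
\end{proof}

\subsection{Number of derivatives}

A form of large degree can have very few derivatives, as a power of a linear form shows.
The next result says that this cannot happen for equations of $\sigma_r$.

\begin{theorem}\label{th:partials}
Let $s\ge1$ be an integer and let $f\in\Oh(W)$ be a nonzero form vanishing on $\sigma_{5ms}$.
Then
$$
 h_f(j)\ \ge\ \binom{E}{j}\quad\text{for all $j$, where } E:=\lceil \tfrac34\,ms^2\rceil .
$$
\end{theorem}

We prove this in \S\ref{se:proof-partials}.
For $r\ge5m$, it gives every equation of $\sigma_r$ a total of $2^{\Omega(r^2/m)}$
linearly independent derivatives.

\section{The barrier for multiplicities}

\subsection{Representatives with few derivatives}

For a closed $G$-stable cone $Z\subseteq W$, let
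$$
 N(Z):=I(Z)^\perp\subseteq\Oh(W).
$$
This graded subspace is stable under triples of unitary matrices.
These are Zariski dense in~$G$, so $N(Z)$ is a $G$-submodule.
Restriction to $Z$ is an isomorphism $N(Z)\simeq\Oh(Z)$ of graded $G$-modules.

\begin{lemma}\label{le:orbit}
Let $w\in W$. Every form $f\in N(\ol{Gw})$ satisfies
$$
 h_f(j)\ \le\ \dim\Oh(\ol{Gw})_j\ \le\ \binom{m^2+j-1}{j}^3\quad\text{for all $j$.}
$$
\end{lemma}

\begin{proof}
Let $g\in I(\ol{Gw})_j$. By~\eqref{eq:adjoint} we have
$\lan\bar g(\partial)f,q\ran=\lan f,gq\ran=0$ for all $q$, so $\bar g(\partial)f=0$.
Thus the conjugate linear map $g\mapsto\bar g(\partial)f$ on $\Oh(W)_j$
factors through $\Oh(\ol{Gw})_j$. This is the first inequality.

For the second, pull back along $(g_1,g_2,g_3)\mapsto(g_1\ot g_2\ot g_3)w$.
This embeds $\Oh(\ol{Gw})_j$ into the space of polynomials that are
homogeneous of degree $j$ in each of three sets of $m^2$ variables.
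\end{proof}

\subsection{The embedding}

\begin{theorem}\label{th:main}
Let $w\in W$ and $r\ge25\,m^{3/2}$. Then restriction to $\sigma_r$ is injective on $N(\ol{Gw})$.
Hence $\Oh(\ol{Gw})$ is isomorphic to a graded $G$-submodule of $\Oh(\sigma_r)$.
\end{theorem}

\begin{proof}
If $m\le625$, then $r\ge m^2$ and $\sigma_r=W$.
So let $m>625$ and put $s:=\lfloor5\sqrt m\rfloor$.
Then $5ms\le r$. Moreover $s\ge4.96\sqrt m$, so $\frac34ms^2\ge18m^2$.

Suppose that a nonzero form $f\in N(\ol{Gw})$ vanishes on $\sigma_r$.
Theorem~\ref{th:partials} and Lemma~\ref{le:orbit} give
$\binom{18m^2}{j}\le\binom{m^2+j-1}{j}^3$ for all~$j$.
Summing over $j\le18m^2$, we obtain
$$
 2^{18m^2}\ \le\ \Bigg(\sum_{j=0}^{18m^2}\binom{m^2+j-1}{j}\Bigg)^{3}
 =\binom{19m^2}{m^2}^3\le\ (19e)^{3m^2}.
$$
This is impossible, because $19e<2^6$.
\end{proof}

\begin{corollary}\label{cor:main}
Let $r\ge25\,m^{3/2}$.

(1) For every $w\in W$ and every $\ula$ we have
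$\mult_\ula(\ol{G'w})\le\mult_\ula(\ol{G'\lan r\ran})$.
That is, there is no multiplicity obstruction to $\br(w)\le r$.

(2) We have $K(m,m,m)\subseteq S(\lan r\ran)$.
\end{corollary}

\begin{proof}
(1) Combine Theorem~\ref{th:main} with Lemma~\ref{le:inherit}.
(2) Apply (1) to a tensor $w$ with $S(w)=K(m,m,m)$.
\end{proof}

So for large $m$ and $25\,m^{3/2}\le r\le m^2/3$, almost every $w\in W$
lies outside the orbit closure of $\lan r\ran$, and no comparison of multiplicities reveals this.

\begin{remark}
1. Part~(2) concerns the orbit closure of the unit tensor.
The barrier in~\cite[Thm.~4.6]{BI11} concerns the orbit, and it requires adding columns to the partitions.

2. Since Theorem~\ref{th:main} gives an embedding of modules,
nothing is gained by counting multiplicities for a reductive subgroup of~$G$.

3. A polynomial separating $w$ from $\sigma_r$ exists whenever $\br(w)>r$,
and a highest weight vector separates some point of $Gw$ from $\sigma_r$.
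The theorem says that its existence cannot be inferred by counting.
\end{remark}

\section{Further examples and an open problem}

\subsection{Tensors of higher order}\label{se:higher}

For larger order, a much cruder count of derivatives already gives a strong barrier.
In this subsection only, let $W=(\C^m)^{\ot D}$ and $G=\GL_m^D$,
with $\sigma_r$ and $N(Z)$ defined as before.

\begin{proposition}\label{pro:higher}
Let $D\ge3$, $w\in W$, and $r\ge4Dm^2\log_2D$.
Then $\Oh(\ol{Gw})$ is isomorphic to a graded $G$-submodule of $\Oh(\sigma_r)$.
\end{proposition}

\begin{proof}
Suppose that a nonzero form $f\in N(\ol{Gw})$ vanishes on $\sigma_r$.
Then $f$ vanishes on all coordinate subspaces of dimension at most~$r$.
So its leading monomial, for any monomial order, involves more than $r$ variables.
Differentiating by $j$-subsets of these variables produces distinct leading monomials,
whence $h_f(j)\ge\binom rj$.

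Lemma~\ref{le:orbit} holds with the exponent $D$ in place of~$3$.
Summing over $j\le r$ as above gives $2^{x/D}\le e(1+x)$ for $x:=r/m^2$.
This inequality fails at $x=4D\log_2D$, and hence for all larger~$x$.
\end{proof}

For example, let $m=2$, $D=2k$, and $w=(e_1\ot e_1+e_2\ot e_2)^{\ot k}$.
Like the matrix multiplication tensor, $w$ is determined up to a scalar by its stabilizer.
A single flattening shows that $\br(w)=2^k$, but multiplicities certify only $O(k\log k)$.

For $D=3$, the bound of Proposition~\ref{pro:higher} exceeds $m^2$ and says nothing.
This is why Theorem~\ref{th:partials} is needed.

\subsection{Matrix multiplication}\label{se:mamu}

The tensor of $n\times n$ matrix multiplication has format $m=n^2$,
and its border rank is at most $n^{9/4+o(1)}=m^{9/8+o(1)}$ by~\cite{OAI26}.
Corollary~\ref{cor:main} therefore does not restrict obstructions for it.
Theorem~\ref{th:degree} gives only a weak constraint: an obstruction proving the lower bound
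$n^{2+c}$ has degree $\Omega(n^{2+2c})$.

Obstructions do exist for $r$ close to $\frac32m$ by~\cite{BI13}.
Thus the reach of the method lies between $m$ and $m^{3/2}$, up to constant factors.
We have not been able to close this gap.

\begin{problem}
Does Corollary~\ref{cor:main} hold for $r=O(m)$, or at least for $r=m^{1+o(1)}$?
\end{problem}

A positive answer would show that multiplicities cannot prove that
the exponent of matrix multiplication exceeds two.

\section{The remaining proofs}\label{se:proofs}

\subsection{Proof of Proposition~\ref{pro:line}}\label{se:proof-line}

We recall a theorem of Jucys and Murphy, cf.~\cite{OV96}.
Let $S_{k+1}$ permute a set consisting of a point $o$ and $k$ further points,
let $S_k$ be the stabilizer of~$o$, and let $J:=\sum_{l\ne o}(o\,l)$.
In any representation of $S_{k+1}$, the element $J$ acts by a scalar on the part having
$S_{k+1}$-type $\nu$ and $S_k$-type~$\mu$.
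If the box $\nu/\mu$ lies in row $i$ and column $j$, this scalar is $j-i$.
Hence, for a vector $\Psi$ in a unitary representation:
\begin{itemize}
\item[(J1)] $\lan J\Psi,\Psi\ran\ge-(m-1)\|\Psi\|^2$
if only $S_{k+1}$-types with at most $m$ rows occur in $\Psi$;
\item[(J2)] $\lan J\Psi,\Psi\ran\ge-m\|\Psi\|^2$
if only $S_k$-types with at most $m$ rows occur in $\Psi$.
\end{itemize}

Let $d:=\deg f$ and $\a:=\a(f)$. We may assume $k:=d-\a>0$.
View $f$ as a symmetric tensor
$$
 F\in(W^*)^{\ot d}=(W_1^*)^{\ot d}\ot(W_2^*)^{\ot d}\ot(W_3^*)^{\ot d}.
$$
For $\pi\in S_d$, let $\pi^{(i)}$ be the unitary operator permuting the $d$ copies of $W_i^*$.
Operators with different superscripts commute, and $\pi^{(1)}\pi^{(2)}\pi^{(3)}F=F$.
For $I\subseteq\{1,\dots,d\}$, let $P_I^{(i)}$ be the average of $\pi^{(i)}$
over the permutations $\pi$ of~$I$.

The powers $v^{\ot|I|}$ with $v\in W_i$ span the symmetric power of $W_i$.
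So $\partial_t^{|I|}f$ vanishes for all indecomposable $t$ iff $P_I^{(1)}P_I^{(2)}P_I^{(3)}F=0$.
The third projector can be omitted, since $\pi^{(3)}F=(\pi^{(1)}\pi^{(2)})^{-1}F$.
Taking $I=\{1,\dots,\a\}$, the definition of $\a$ gives
$$
 \Psi:=P_I^{(1)}P_I^{(2)}F\ne0,\qquad
 P_{I\cup\{l\}}^{(1)}P_{I\cup\{l\}}^{(2)}F=0\quad\text{for all $l>\a$.}
$$
We have $(\a+1)P^{(i)}_{I\cup\{l\}}=\big(1+\sum_{b\in I}(b\,l)^{(i)}\big)P_I^{(i)}$, and therefore
\begin{equation}\label{eq:kill}
 \Big(1+\sum_{b\in I}(b\,l)^{(1)}\Big)\Big(1+\sum_{c\in I}(c\,l)^{(2)}\Big)\Psi=0
 \quad\text{for all $l>\a$.}
\end{equation}

Take the inner product of~\eqref{eq:kill} with $\Psi$.
The vector $\Psi$ is fixed by $\pi^{(1)}$ and by $\pi^{(2)}$ for every permutation $\pi$ of~$I$.
Conjugating by such operators, we may replace $b$ and $c$ by $1$ in each term.
Summation over $l$ then yields
\begin{equation}\label{eq:sum}
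 0=k\|\Psi\|^2+\a\lan J_1\Psi,\Psi\ran+\a\lan J_2\Psi,\Psi\ran+\a^2\lan J_{12}\Psi,\Psi\ran,
\end{equation}
where
$$
 J_i:=\sum_{l>\a}(1\,l)^{(i)},\qquad J_{12}:=\sum_{l>\a}(1\,l)^{(1)}(1\,l)^{(2)} .
$$
These are the images of $J$ under three actions of the group $S_{k+1}$
permuting $\{1,\a+1,\dots,d\}$, with $o=1$.

By Schur--Weyl duality, the action $\pi\mapsto\pi^{(i)}$ involves only types
with at most $\dim W_i=m$ rows. So (J1) applies to $J_1$ and $J_2$.

The action $\pi\mapsto\pi^{(1)}\pi^{(2)}$ involves types with up to $m^2$ rows,
but the symmetry of $F$ excludes these from~$\Psi$.
Indeed, each $\pi\in S_k$ fixes $I$ pointwise, so $\pi^{(1)}\pi^{(2)}\Psi=(\pi^{-1})^{(3)}\Psi$.
If $\chi_\mu$ is the character of a type $\mu$ with more than $m$ rows, it follows that
$$
 \sum_{\pi\in S_k}\chi_\mu(\pi)\,\pi^{(1)}\pi^{(2)}\Psi
 =\sum_{\pi\in S_k}\chi_\mu(\pi)\,\pi^{(3)}\Psi=0 .
$$
So (J2) applies to $J_{12}$.

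Now~\eqref{eq:sum} gives $k\le2(m-1)\a+m\a^2$.
Hence $d\le(2m-1)\a+m\a^2\le3m\a^2$. \qed

\subsection{Products of principal minors}\label{se:minors}

Let $\GL_s\times\GL_s$ act on the space $\Mat_s$ of $s\times s$ matrices by $x\mapsto gxh^{-1}$.
Let $B_s$ be the Borel subgroup of pairs with $g$ lower and $h$ upper triangular.
We write $p_i$ for the upper left and $q_i$ for the lower right $i\times i$ minor.
For a partition $\eta$ with at most $s$ parts put
$$
 \Delta_\eta:=\prod_{i=1}^s p_i^{\,\eta_i-\eta_{i+1}},\qquad
 \nabla_\eta:=\prod_{i=1}^s q_i(\partial)^{\,\eta_i-\eta_{i+1}} .
$$

By Cauchy's formula~\cite{GW09}, $\Oh(\Mat_s)$ is a direct sum of pairwise nonisomorphic
irreducible modules indexed by the~$\eta$.
Its $B_s$-eigenvectors are the multiples of the $\Delta_\eta$.
Dually, the differential operators with constant coefficients form a direct sum
of irreducible modules $M_\eta$ of order $|\eta|$ and dimension $(\dim V_\eta(\GL_s))^2$.
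Their $B_s$-eigenvectors are the multiples of the $\nabla_\eta\in M_\eta$.

Write $x=\left(\begin{smallmatrix}x'&u\\ v&x''\end{smallmatrix}\right)$,
with $x''$ of size $i$ and $x'$ invertible, and put $y:=x''-v\,x'^{-1}u$.
Split $\eta$ into its first $s-i$ parts $\eta'$ and its last $i$ parts $\eta''$.
From $p_{s-i+j}(x)=\det(x')\,p_j(y)$ we get
\begin{equation}\label{eq:schur}
 \Delta_\eta(x)=\Delta_{\eta'}(x')\,\Delta_{\eta''}(y).
\end{equation}

\begin{lemma}\label{le:block}
Let $0\le n\le s$ and $\eta_s\ge n$. Then $h_{\Delta_\eta}(j)\ge\binom{e}{j}$ for all $j$,
where $e:=ns-\lfloor n^2/4\rfloor\ge\frac34ns$.
\end{lemma}

\begin{proof}
1. We first claim that, if $\eta_s\ge1$, then $q_i(\partial)\Delta_\eta$
is a nonzero multiple of $\Delta_{\tilde\eta}$,
where $\tilde\eta$ arises from $\eta$ by lowering the last $i$ parts by one.

Suppose $i=s$. Then $\det(\partial)\Delta_\eta$ transforms under $B_s$ like $\Delta_{\tilde\eta}$,
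so it is a multiple of it. It is nonzero, since~\eqref{eq:adjoint} gives
$\lan\det(\partial)\Delta_\eta,\Delta_{\tilde\eta}\ran=\|\Delta_\eta\|^2$.
The general case follows from this one and~\eqref{eq:schur},
because $q_i(\partial)$ differentiates only in $x''$, and $y$ is a translate of~$x''$.

2. The operator $\nabla_\kappa$ is a product of $\kappa_1$ factors $q_i(\partial)$.
By the claim, $\nabla_\kappa\Delta_\eta\ne0$ whenever $\kappa_1\le n$.
Let $M$ be the sum of the $M_\kappa$ with $|\kappa|=j$ and $\kappa_1\le n$.
The operators in $M$ annihilating $\Delta_\eta$ form a $B_s$-stable subspace.
This subspace contains no $B_s$-eigenvector, so it is zero by the Lie--Kolchin theorem.
Thus $h_{\Delta_\eta}(j)\ge\dim M$.

3. By the Robinson--Schensted--Knuth correspondence~\cite{Ful97},
$\dim M$ is the number of $s\times s$ matrices of nonnegative integers with sum $j$
whose shape $\kappa$ has $\kappa_1\le n$.
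Here $\kappa_1$ is the largest sum of entries along a chain of distinct cells
that is weakly increasing in both coordinates.
Such a chain meets each antidiagonal at most once.
So every $0/1$ matrix with sum $j$ supported on the $n$ longest antidiagonals is counted.
These antidiagonals have lengths $s,s-1,s-1,s-2,\dots$, which add up to~$e$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:partials}}\label{se:proof-partials}

Put $r:=5ms$. Since $f\ne0$ and $\sigma_{m^2}=W$, we have $s\le m$.

\emph{Step 1: Degeneration.}
Write a tensor $x\in W$ as the tuple $(x_1,\dots,x_m)$ of its slices $x_a\in\Mat_m$.
The group $\Gamma:=(\GL_m\times\GL_m)^m$ acts on $W$, each slice being transformed independently.
By Borel's fixed point theorem, the closure of the $\Gamma$-orbit of $[f]$ in projective space
contains a point fixed by the Borel subgroup $B_m\times\cdots\times B_m$.
By \S\ref{se:minors}, this point is represented by
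$$
 \Delta(x)=\prod_{a=1}^m\Delta_{\zeta_a}(x_a)
$$
for some partitions $\zeta_a=(\zeta_{a,1},\dots,\zeta_{a,m})$.
By (D1) we have $h_f(j)\ge h_\Delta(j)$ for all~$j$.

\emph{Step 2: The partitions have long tails.}
The group $\Gamma$ does not preserve $\sigma_r$. However, for integers $0\le\rho_a\le m$
it preserves the variety
$$
 X_\rho:=\{x\in W\mid \operatorname{rank}x_a\le\rho_a\text{ for all }a\},
$$
which is contained in $\sigma_{|\rho|}$, where $|\rho|:=\sum_a\rho_a$.

Suppose $|\rho|\le r$. By Corollary~\ref{cor:order}, $f$ vanishes to order at least
$(r-|\rho|)^2/(12m)$ at every point of $X_\rho$.
The forms with this property make up a $\Gamma$-stable linear space, which thus contains~$\Delta$.
On diagonal slices $x_a=\operatorname{diag}(y_{a,1},\dots,y_{a,m})$
we have $\Delta=\prod_{a,i}y_{a,i}^{\zeta_{a,i}}$.
Consider the point of $X_\rho$ with $y_{a,i}=1$ for $i\le\rho_a$ and $y_{a,i}=0$ otherwise.
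The order of this monomial there is the sum of the exponents with $i>\rho_a$. Hence
\begin{equation}\label{eq:tail}
 \sum_{a=1}^m\ \sum_{i>\rho_a}\zeta_{a,i}\ \ge\ \frac{(r-|\rho|)^2}{12m}.
\end{equation}

\emph{Step 3: Blocks.}
Let $T:=\lfloor m/s\rfloor$. Cut each $\zeta_a$ into $T$ blocks of $s$ consecutive parts,
followed by a remainder of fewer than $s$ parts. Put
$$
 n_{a,t}:=\min\{s,\ \zeta_{a,ts}\}\qquad(1\le a\le m,\ 1\le t\le T).
$$
We claim that
\begin{equation}\label{eq:many}
 \sum_{a,t}n_{a,t}\ >\ ms .
\end{equation}

Assume otherwise. Let $u_a$ be the number of $t$ with $n_{a,t}=s$; these are $t=1,\dots,u_a$.
Define $\theta$ by $\sum_au_a=\theta m$. Our assumption implies
$$
 0\le\theta\le1,\qquad \sum_a\sum_{t>u_a}n_{a,t}\le(1-\theta)ms .
$$
Choose $\rho_a:=\min\{m,\,s(u_a+1)\}$, so that $|\rho|\le(1+\theta)ms\le r$.
Each index $i$ with $\rho_a<i\le m$ satisfies $ts<i\le(t+1)s$ for some $u_a<t\le T$,
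and then $\zeta_{a,i}\le\zeta_{a,ts}=n_{a,t}$.
So the left side of~\eqref{eq:tail} is at most $(1-\theta)ms^2$.
The right side is at least $(4-\theta)^2ms^2/12$.
This is a contradiction, since
$$
 (4-\theta)^2-12(1-\theta)=(2+\theta)^2>0 .
$$

\emph{Step 4: Counting derivatives.}
Restrict $\Delta$ to the tensors whose slices are block diagonal,
with $T$ blocks of size $s$ and one remaining block.
By~\eqref{eq:schur}, the restriction is a product of nonzero forms in disjoint sets of variables.
The factor belonging to block $t$ of slice $a$ is $\Delta_\eta$ with
$\eta=(\zeta_{a,(t-1)s+1},\dots,\zeta_{a,ts})$, and $\eta_s\ge n_{a,t}$.

By Lemma~\ref{le:block}, the polynomial $H_{\Delta_\eta}(z)$ dominates $(1+z)^{e_{a,t}}$
coefficientwise, for an integer $e_{a,t}\ge\frac34s\,n_{a,t}$.
By~\eqref{eq:many} we have $\sum_{a,t}e_{a,t}\ge E$.
Now (D2) and (D3) show that $H_\Delta(z)$ dominates $(1+z)^E$.
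Together with Step~1, this gives $h_f(j)\ge\binom Ej$ for all~$j$. \qed

\end{document}
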